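# Sets of multiple recurrence that fail for two commuting transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a set $R\subseteq\mathbb N$ that is a set of measurable multiple recurrence of every order, but is not a set of recurrence for two commuting transformations, even in the topological sense. Thus Szemerédi's theorem holds with the common difference restricted to $R$, while the colouring version of the corners theorem fails. This answers a question of Bergelson from 1996. The set comes from the jets of the curve $e^s+e^v=2$. We show that an identity along this curve is detected by two commuting transformations and cannot be detected by the powers of one.

## 1. Introduction

Furstenberg [Fu1] proved Szemerédi's theorem by establishing multiple recurrence for the powers of one transformation. Furstenberg and Katznelson [FK1] extended this to commuting transformations. Both theorems were later refined by restricting the return time to an IP set [FK2], to the values of a polynomial vanishing at zero [BL1], or to the shifted primes [FHK]. In each case the same set of times works for powers and for commuting transformations.

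The structure theories of the two settings are different. The averages of one transformation are governed by nilsystems [HK1], while Host's analysis of commuting transformations [H] passes through extensions that resemble products. Donoso and Sun [DS] introduced topological cubes to measure how far a minimal system $(X,S,T)$ is from a product of two single transformations, and characterized the systems with a product extension. For such systems, recurrence of the pair $S,T$ reduces to recurrence of one transformation (Remark 5.2). We show that in general no reduction of this kind exists, even if recurrence of all orders is available.

### 1.1. Recurrence for powers and for commuting transformations

A set $R\subseteq\mathbb N$ is a *set of $k$-recurrence* if for every invertible probability preserving system $(X,\mu,T)$ and every $A$ with $\mu(A)>0$ there is $n\in R$ with
$$\mu(A\cap T^{-n}A\cap\dots\cap T^{-kn}A)>0 .$$
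It is *good for two commuting transformations* if, for all commuting $S,T$ and every $A$ with $\mu(A)>0$, some $n\in R$ satisfies $\mu(A\cap S^{-n}A\cap T^{-n}A)>0$.

Bergelson [B, Question 8] asked whether recurrence for powers implies recurrence for commuting transformations. In Frantzikinakis's problem list [F2] the question takes the following form. Is there a set that is good for every pair of powers $T^{a},T^{b}$, but not for two commuting transformations? Our main theorem gives a set that is good for any number of powers.

**Theorem 1.1.** *There is a set $R\subseteq\mathbb N$ with the following properties.*

1. *$R$ is a set of $k$-recurrence for every $k\in\mathbb N$.*
2. *There are a minimal topological system $(X,S,T)$ with commuting transformations $S$ and $T$ and a nonempty open set $U\subseteq X$ such that $U\cap S^{-n}U\cap T^{-n}U=\emptyset$ for all $n\in R$.*

Every invariant measure on $X$ gives $U$ positive measure, so $R$ is not good for two commuting transformations. Combinatorially, $R$ separates the one-dimensional patterns from all others.

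**Corollary 1.2.** *Let $R$ be the set of Theorem 1.1 and let $F\subseteq\mathbb Z^d$ be finite and nonempty. The following are equivalent:*

1. *$F$ is contained in a line;*
2. *every subset of $\mathbb Z^d$ of positive upper Banach density contains $x+nF$ for some $x\in\mathbb Z^d$ and $n\in R$;*
3. *every finite colouring of $\mathbb Z^d$ has a monochromatic set $x+nF$ with $n\in R$.*

The closest earlier work separates different orders of recurrence. Furstenberg [Fu2] gave a set of $1$-recurrence that is not a set of $2$-recurrence. Frantzikinakis, Lesigne and Wierdl [FLW] separated $k$ from $k+1$ by restricting the values of a polynomial phase, and we follow their scheme of weighted averages. New obstructions for one transformation were found recently by Alweiss [A] and by Alweiss and Farhangi [AF]. In the opposite direction, Frantzikinakis [F1] showed that the correlation sequences of commuting transformations, and those of powers, span the same space up to errors that are small in uniform density. This suggests looking for $R$ inside a very sparse set.

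The proof has four ingredients.

1. *An identity.* The equation $e^s+e^v=2+zt^N$ in $\mathbb Q[t]/(t^{N+1})$ lets two commuting transformations detect the parameter $z$. This is a unipotent analogue of the relation in Ledrappier's three-dot system [Led].
2. *Bounded degree.* A polynomial identity along arithmetic progressions that detects $z$ has degree bounded independently of $N$.
3. *Unbounded degree.* For large $N$, no polynomial of bounded degree detects $z$. This follows from the Graham–Rothschild theorem, a noetherianity theorem of Sam and Snowden, and the linear independence of iterated integrals.
4. *Characteristic factors.* Averages along progressions with a polynomial difference in $\mathbb Z^d$ are controlled by the pro-nilfactor of the whole action. Hence polynomial identities are the only way in which progressions could detect $z$.

### 1.2. Organization of the paper

Section 2 fixes notation. Section 3 introduces the curve and proves the algebraic statements. In Section 4 we prove multiple recurrence along the curve. In Section 5 we transfer the construction to the integers and prove Theorem 1.1 and Corollary 1.2. The published results that we use are stated in Appendix A.

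## 2. Notation

We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi i x}$. For a bounded sequence on $\mathbb Z^m$, the symbol $\mathbb E_w$ denotes the common limit of its averages along all Følner sequences. All the means below exist by Theorem A.1. If a mean over $\mathbb Z^m\times\mathbb Z^{m'}$ and the inner means exist, then it equals the iterated mean [BL2].

A *$\mathbb Z^d$-system* is a standard probability space $(X,\mu)$ with a measure preserving action $(T_u)_{u\in\mathbb Z^d}$. We write $T_uf=f\circ T_u$. For subgroups $H_1,\dots,H_s$ of $\mathbb Z^d$, the *box seminorm* is defined by
$$|||f|||_{H_1,\dots,H_s}^{2^s}=\mathbb E_{h_1\in H_1}\cdots\mathbb E_{h_s\in H_s}\int\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}T_{\omega\cdot h}f\,d\mu,$$
where $\mathcal C$ is complex conjugation. It does not decrease when subgroups are added to the list or are replaced by smaller ones.

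We let $\mathcal N_H$ denote the join of the Host–Kra factors of the action of $H$. Thus $\mathbb E(f|\mathcal N_H)=0$ if and only if $|||f|||_{H,\dots,H}=0$ for lists of every length, and $\mathcal N_{\{0\}}$ is the whole system. A *dual function along $H$* is the limit in $L^2$ of the averages of $\prod_{\omega\neq0}T_{\omega\cdot h}f_\omega$ over $h\in H^s$, where the $f_\omega$ are bounded.

A *nilsequence* on $\mathbb Z^d$ is a sequence $\phi(g(u)\Gamma)$. Here $G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice in $G$, $\phi\in C(G/\Gamma)$, and $\log g$ is a polynomial map. The lattice defines a rational form $\mathfrak g_{\mathbb Q}$ of the Lie algebra of $G$.

## 3. The curve and its algebraic properties

### 3.1. Definition and basic properties

For $N\ge2$, let $\mathcal O=\mathbb Q[t]/(t^{N+1})$ and $\mathfrak m=t\mathcal O$. Put
$$\phi_1(X)=\log(1+X),\qquad \phi_2(X)=\log(1-X),\qquad E=\{(s,v)\in\mathfrak m\times\mathfrak m: s+v\in t^2\mathcal O\}.$$

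**Definition 3.1.** The polynomial map $\mathbf n\colon\mathfrak m\times\mathbb Q\to E$ is
$$\mathbf n(a,z)=\bigl(\phi_1(a),\ \phi_2(a)+zt^N\bigr).$$

If $(s,v)=\mathbf n(a,z)$, then $e^s=1+a$ and $e^v=1-a+zt^N$. Hence
$$e^s+e^v=2+zt^N.\tag{3.1}$$

Let $E_a$ be the image of the differential of $\mathbf n(\cdot,0)$ at $a$.

**Lemma 3.2.** *We have $E=E_0+E_t$. In particular the values of $\mathbf n(\cdot,0)$ span $E$.*

*Proof.* We have $E_a=\{(b,-b\frac{1+a}{1-a}):b\in\mathfrak m\}$. Since $\frac{1+t}{1-t}-1$ is $t$ times a unit, $E_0+E_t$ contains $\{0\}\times t^2\mathcal O$. It also contains every $(b,-b)$. ∎

The main result of this section is the following. We postpone the proof to the end of Section 3.3.

**Theorem 3.3.** *For every $k\geq1$ there is $N\geq 2$ for which there are no polynomials $f_0,\dots,f_k\colon E\to\mathbb Q$, of any degree, satisfying*
$$\sum_{j=0}^k f_j\bigl(y+j\,\mathbf n(a,z)\bigr)=z\qquad\text{for all }y\in E,\ a\in\mathfrak m,\ z\in\mathbb Q.\tag{3.2}$$

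### 3.2. Identities along progressions have bounded degree

The next argument is modelled on the classical proof that the radical of a differential ideal is a differential ideal. It depends on all the points $y+j\mathbf n$ moving in the same direction.

**Lemma 3.4.** *If (3.2) holds, then every $f_j$ has degree at most $4k$.*

*Proof.* Fix $a,b\in\mathfrak m$ and put $\gamma(r)=\mathbf n(a+rb,0)$. For $i\geq0$ let
$$\Phi_i(r,y)=\sum_{j=0}^k j^i f_j(y+j\gamma(r)),$$
with $0^0=1$. Let $D$ and $D'$ be the derivatives in $y$ along $\gamma'(r)$ and $\gamma''(r)$. These operators commute, $\partial_r\Phi_i=D\Phi_{i+1}$, and $\Phi_0=0$.

We claim that $D^{2i}\Phi_i=0$ for all $i$. If this holds for $i$, then differentiating in $r$ gives
$$2i\,D'D^{2i-1}\Phi_i+D^{2i+1}\Phi_{i+1}=0,$$
where the first term is absent for $i=0$. Applying $D$ removes the first term and proves the claim for $i+1$.

So $D^{2k}\Phi_i=0$ for $0\le i\le k$. The Vandermonde matrix $(j^i)$ is invertible, and therefore $D^{2k}f_j=0$ for every $j$. Taking $r=0$ and letting $b$ vary, we see that $f_j$ has degree less than $2k$ on every coset of $E_a$. The lemma follows from Lemma 3.2. ∎

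### 3.3. Polynomials of bounded degree

For a word $\tau=\tau_1\cdots\tau_l$ in the letters $1,2$, define a power series $I_\tau$ by
$$I_\emptyset=1,\qquad I_\tau(0)=0,\qquad I_\tau'=\phi_{\tau_1}'\,I_{\tau_2\cdots\tau_l}\quad(l\geq1).$$
By Leibniz's rule and induction, for $m,l\geq1$,
$$I_\tau^{(m)}(0)=\sum_{B_1,\dots,B_l}\ \prod_{i=1}^l\phi_{\tau_i}^{(|B_i|)}(0)\in\mathbb Z.\tag{3.3}$$
The sum is over the partitions of $[m]=\{1,\dots,m\}$ into $l$ nonempty blocks, listed in increasing order of their least elements.

The following fact about iterated integrals is classical. We include the proof.

**Lemma 3.5.** *The series $I_\tau$ are linearly independent over $\mathbb C(X)$.*

*Proof.* Take a nontrivial relation $\sum r_\tau I_\tau=0$ in which the maximal length $l$ is as small as possible, and then the number of words of length $l$ is as small as possible. Clearly $l\geq1$. Normalize one coefficient of length $l$ to be $1$.

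The derivative of the relation is smaller, so all its coefficients vanish. Thus $r_\tau$ is constant for $|\tau|=l$, and for $|\tau|=l-1$,
$$r_\tau'+\frac{r_{1\tau}}{X+1}+\frac{r_{2\tau}}{X-1}=0 .$$
Taking residues gives $r_{1\tau}=r_{2\tau}=0$, a contradiction. ∎

Fix $K\geq1$. A *labelled partition* of a finite nonempty set $A$ is a pair $(\pi,\tau)$, where $\pi$ is a partition of $A$ into at most $K$ blocks and $\tau\colon\pi\to\{1,2\}$. Let $\mathcal F(A)$ be the free abelian group on the labelled partitions. Let $\mathbf 1\in\mathcal F(A)$ be the partition with one block, labelled $2$.

For any partition $\sigma$ of $A$, with no bound on its number of blocks, put
$$\rho_\sigma=\sum_{(\pi,\tau)}\Bigl(\prod_{B\in\pi}\phi_{\tau(B)}^{(m_B)}(0)\Bigr)\,(\pi,\tau)\ \in\mathcal F(A).$$
The sum is over the labelled partitions for which $\pi$ is equal to or coarser than $\sigma$, and $m_B$ is the number of blocks of $\sigma$ contained in $B$. Let $\mathcal R(A)$ be the subgroup generated by the $\rho_\sigma$.

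**Lemma 3.6.** *For every sufficiently large prime $p$ there is $N\geq2$ such that $\mathbf 1\in\mathcal R([N])+p\mathcal F([N])$.*

*Proof.* By Lemma 3.5 there is $M\geq K$ such that the integer vectors $(I_\tau^{(m)}(0))_{1\le m\le M}$, for $1\le|\tau|\le K$, are linearly independent. They remain independent modulo every large prime $p$. Fix such a prime, take $N$ large, and let $c\colon\mathcal F([N])\to\mathbb F_p$ be a homomorphism vanishing on $\mathcal R([N])$. It suffices to show that $c(\mathbf 1)=0$.

Listing blocks by their least elements turns labellings into words. Colour each partition $\pi$ with $l\le K$ blocks by the vector $(c(\pi,\tau))_{|\tau|=l}$. Apply Theorem A.5 once for each $l\le K$. This gives a partition $\sigma_0$ of $[N]$ into $M$ blocks, and elements $c_\tau\in\mathbb F_p$, such that $c(\pi,\tau)=c_\tau$ for every labelled coarsening $(\pi,\tau)$ of $\sigma_0$.

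For $1\le m\le M$, let $\sigma$ be a coarsening of $\sigma_0$ with $m$ blocks. By (3.3),
$$0=c(\rho_\sigma)=\sum_{1\le|\tau|\le K}c_\tau I_\tau^{(m)}(0).$$
Hence all the $c_\tau$ vanish. In particular $c(\mathbf 1)=0$. ∎

To pass from $\mathbb F_p$ to $\mathbb Q$, we need to control torsion uniformly in $N$.

**Lemma 3.7.** *There is $N\ge2$ such that a nonzero multiple of $\mathbf 1$ belongs to $\mathcal R([N])$.*

*Proof.* Pulling back partitions makes $\mathcal F$ a contravariant functor on finite nonempty sets and surjections. It is generated by the finitely many labelled partitions of $[l]$ into singletons, for $l\le K$. Pullback preserves $\mathbf 1$ and sends each $\rho_\sigma$ to an element of the same form. So
$$\mathcal M=\mathcal F/(\mathcal R+\mathbb Z\mathbf 1)$$
is a finitely generated functor. By Theorem A.6 its torsion subfunctor is finitely generated. Hence one integer $q\geq1$ annihilates the torsion of $\mathcal M(A)$ for all $A$.

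Choose a large prime $p\nmid q$, and take $N$ from Lemma 3.6. Then $\mathbf 1\equiv py$ modulo $\mathcal R([N])$ for some $y$. The class of $y$ in $\mathcal M([N])$ is annihilated by $p$, so it is zero. Thus $y\equiv h\mathbf 1$ modulo $\mathcal R([N])$ for some $h\in\mathbb Z$, and $(1-ph)\mathbf 1\in\mathcal R([N])$. ∎

*Proof of Theorem 3.3.* Take $K=4k$ and let $N$ be given by Lemma 3.7. Suppose that (3.2) holds. By Lemma 3.4, $P(u)=\sum_jf_j(ju)$ has degree at most $K$, and $P(\mathbf n(a,z))=z$. Extend $P$ to $\mathfrak m\times\mathfrak m$ without increasing its degree.

For a nonempty $B\subseteq[N]$, put $w_{B,1}=(t^{|B|},0)$ and $w_{B,2}=(0,t^{|B|})$. Define $c\colon\mathcal F([N])\to\mathbb Q$ by
$$c(\pi,\tau)=\Bigl(\prod_{B\in\pi}\partial_{w_{B,\tau(B)}}\Bigr)P\,(0).$$
Since $P(0,zt^N)=z$, we have $c(\mathbf 1)=1$.

Given a partition $\sigma$ of $[N]$, substitute $a=\sum_{C\in\sigma}\epsilon_Ct^{|C|}$ in the identity $P(\phi_1(a),\phi_2(a))=0$, with indeterminates $\epsilon_C$. If $B$ is a union of $m_B$ blocks of $\sigma$, then the coefficient of $\prod_{C\subseteq B}\epsilon_C$ in $\phi_i(a)$ is $\phi_i^{(m_B)}(0)t^{|B|}$. By the chain rule, the coefficient of $\prod_{C\in\sigma}\epsilon_C$ in $P(\phi_1(a),\phi_2(a))$ is therefore $c(\rho_\sigma)$. Partitions with more than $K$ blocks do not contribute, because $\deg P\le K$.

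So $c$ vanishes on $\mathcal R([N])$ and $c(\mathbf 1)=1$. This contradicts Lemma 3.7. ∎

## 4. Recurrence along the curve

Fix $k$, and fix $N$ as in Theorem 3.3. Let $\Lambda\subseteq E$ be the lattice of pairs with integer coefficients. Let $W\subseteq\mathfrak m$ be the lattice of elements whose coefficients are multiples of $N!$. In the natural bases, $\mathbf n\colon W\times\mathbb Z\to\Lambda$ is a polynomial map with integer coefficients that vanishes at $0$.

The main theorem of this section is:

**Theorem 4.1.** *For every irrational $\theta$, every $\Lambda$-system and all bounded $f_0,\dots,f_k$,*
$$\mathbb E_{(a,z)\in W\times\mathbb Z}\ e(\theta z)\int\prod_{j=0}^kT_{j\mathbf n(a,z)}f_j\,d\mu=0.\tag{4.1}$$

### 4.1. The characteristic factor

The standard seminorm estimates give control only in the directions of the leading coefficients. We gain the remaining directions one at a time. The idea of improving a seminorm estimate by passing to dual functions comes from Frantzikinakis and Kuca [FKu]. We start with two lemmas, valid in any $\mathbb Z^d$-system. Below, $e_1,\dots,e_s$ is the standard basis of $\mathbb Z^s$.

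**Lemma 4.2.** *Let $D$ be a dual function along $F\le\mathbb Z^d$, let $q\colon\mathbb Z\to F$ be a polynomial, and let $\epsilon>0$. For every large $s$ there are a set $X'$ with $\mu(X')>1-\epsilon$ and finitely many bounded measurable functions $B_{l,i}$ on $X\times\mathbb Z^s$ such that*
$$\Bigl|1_{X'}(x)D(T_{q(r)}x)-\sum_l\prod_{i=1}^sB_{l,i}(x,h+re_i)\Bigr|\le\epsilon$$
*for all $x\in X$, $r\in\mathbb Z$ and $h\in\mathbb Z^s$.*

*Proof.* By Theorems A.2(4) and A.4(2), for almost every $x$ the sequence $D(T_{q(r)}x)$ is uniformly within $\epsilon/2$ of a sequence $\phi(g_x^ry_x)$. We may take $(G/\Gamma,\phi)$ from a fixed countable list. By the Jankov–von Neumann theorem, all these data can be chosen measurably in $x$. On a set $X'$ of measure greater than $1-\epsilon$, only finitely many pairs $(G/\Gamma,\phi)$ occur. We treat the corresponding pieces of $X'$ separately and add the results.

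Let $s$ exceed the step of $G$. By Theorem A.4(3) and the Stone–Weierstrass theorem, $\phi(g^ry)$ is within $\epsilon/2$ of a fixed finite sum of products
$$\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\phi_\omega(g^{r+\omega\cdot h}y),$$
uniformly in $g,y,r,h$. For each $\omega$ choose $i$ with $\omega_i=1$. Then $r+\omega\cdot h=\omega\cdot(h+re_i)$. Grouping the factors according to $i$ gives the result. ∎

**Lemma 4.3.** *Let $p=q+q'$, where $q\colon\mathbb Z\to F$ and $q'\colon\mathbb Z\to\mathbb Z^d$ are polynomials with integer coefficients, and $q'$ is nonconstant with leading coefficient $v$. Let $f_0,\dots,f_k$ be bounded. Suppose that $\mathbb E(f_m|\mathcal N_{\mathbb Zv})=0$ for some $m$, and that $f_j$ is $\mathcal N_F$-measurable for all $j\ne m$. Then*
$$\mathbb E_r\int\prod_{j=0}^kT_{jp(r)}f_j\,d\mu=0 .$$

*Proof.* By Theorem A.2(4) we may assume that $f_j$ is a dual function along $F$ for each $j\neq m$. With $c_j=j-m$, the integral equals
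$$\int f_m(x)\prod_{j\ne m}f_j\bigl(T_{c_jq(r)}T_{c_jq'(r)}x\bigr)\,d\mu(x).$$
Apply Lemma 4.2 to each $f_j$ and $c_jq$, with a common $s$. Up to an error $O(\epsilon)$ that is uniform in $r$ and $h$, the integral is a finite sum of terms
$$\int f_m(x)\prod_{j\neq m}\prod_{i=1}^sB_{j,i}\bigl(T_{c_jq'(r)}x,\ h+re_i\bigr)\,d\mu(x).\tag{4.2}$$

We now realize the shift in $h$ as part of an action. Take a compact metric model of $X$. Let $x$ have law $\mu$ and let $h$ be uniform in $[1,M]^s$. Consider the joint law of $x$ and the arrays
$$\bigl(B(T_ux,h+h')\bigr)_{(u,h')\in\mathbb Z^d\times\mathbb Z^s},$$
where $B$ ranges over the finitely many functions that occur. A weak limit as $M\to\infty$ defines a $\mathbb Z^d\times\mathbb Z^s$-system $(\tilde X,\tilde\mu)$. It extends $X$, with $\mathbb Z^s$ acting trivially on $X$. For each $r$, the averages of (4.2) over $h$ converge along the chosen subsequence to
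$$\int f_m\prod_{j\neq m}\prod_{i=1}^sT_{(c_jq'(r),\,re_i)}b_{j,i}\,d\tilde\mu,\tag{4.3}$$
where the $b_{j,i}$ are coordinate functions.

The polynomials in (4.3) are nonconstant and have nonconstant pairwise differences. Their leading coefficients have the form $(c_jv,0)$ or $(c_jv,e_i)$. On functions of $X$ these elements act as $c_jv$. Since $f_m$ is orthogonal to $\mathcal N_{\mathbb Zv}=\mathcal N_{k!\mathbb Zv}$, all its box seminorms in these directions vanish. By Theorem A.3, the mean of (4.3) over $r$ is zero. Letting $\epsilon\to0$ finishes the proof. ∎

**Proposition 4.4.** *Let $P\colon\mathbb Z^b\to\mathbb Z^d$ be a polynomial map with integer coefficients such that $P(0)=0$ and the values of $P$ span $\mathbb Q^d$. For bounded $f_0,\dots,f_k$, the mean*
$$\mathbb E_w\int\prod_{j=0}^kT_{jP(w)}f_j\,d\mu$$
*is unchanged when every $f_j$ is replaced by $\mathbb E(f_j|\mathcal N_{\mathbb Z^d})$.*

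*Proof.* Suppose that all the $f_j$ are $\mathcal N_F$-measurable, where $F$ is a proper direct summand of $\mathbb Z^d$. This holds for $F=\{0\}$. Write $\mathbb Z^d=F\oplus F'$, and let $P'$ be the $F'$-component of $P$. It is nonconstant. Choose a primitive $w_1\in\mathbb Z^b$ at which the top homogeneous part of $P'$ takes a nonzero value $v$.

For every $w_0$, the polynomial $r\mapsto P'(w_0+rw_1)$ has leading coefficient $v$. We average first along these lines. By Lemma 4.3, the $f_j$ may then be replaced, one after another, by $\mathbb E(f_j|\mathcal N_{\mathbb Zv})$. By Theorem A.2(1) and (2), the new functions are measurable with respect to $\mathcal N_{F_1}$, where $F_1=\mathbb Z^d\cap(\mathbb QF+\mathbb Qv)$.

The rank of $F$ has increased. After $d$ steps we reach $\mathbb Z^d$. Each of the factors used contains $\mathcal N_{\mathbb Z^d}$ and is mapped into itself by the later projections, so the resulting functions are $\mathbb E(f_j|\mathcal N_{\mathbb Z^d})$. ∎

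### 4.2. Proof of Theorem 4.1

By ergodic decomposition we may assume that the system is ergodic. We average first over $a$, with $z$ fixed. Since $\mathbf n(a,z)=\mathbf n(a,0)+\mathbf n(0,z)$, Lemma 3.2 and Proposition 4.4 allow us to assume that every $f_j$ is $\mathcal N_\Lambda$-measurable. By Theorem A.2(3) and approximation in $L^2$, we may assume that the $f_j$ are continuous functions on an ergodic nilsystem. By unique ergodicity, the left side of (4.1) then has the form
$$\mathbb E_{(y,a,z)\in\Lambda\times W\times\mathbb Z}\ e(\theta z)\prod_{j=0}^k\psi_j\bigl(g(y+j\mathbf n(a,z))\Gamma\bigr),\tag{4.4}$$
with $\psi_j\in C(G/\Gamma)$, $\log g$ polynomial and $g(0)=1$.

*Separating the rational part.* Write $\mathbb R=\mathbb Q\oplus C$ as rational vector spaces, with $\theta\in C$. We claim that $g=\tilde g\gamma$, where $\log\tilde g$ has coefficients in $\mathfrak g_{\mathbb Q}\otimes C$, $\log\gamma$ has coefficients in $\mathfrak g_{\mathbb Q}$, and neither has a constant term.

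Suppose that such a factorization holds modulo a term of the lower central series. Then $\log((\tilde g\gamma)^{-1}g)$ takes values in the Lie algebra of that term. Split its coefficients into their two components and add these to $\log\tilde g$ and $\log\gamma$. This gives the factorization modulo the next term, and the claim follows by induction.

The sequence $\gamma(y)\Gamma$ is periodic and consists of rational points. Write
$$\log\tilde g=\sum_l\alpha_l\xi_l,$$
where $\alpha_1=\theta,\alpha_2,\dots$ are finitely many rationally independent elements of $C$, and each $\xi_l\colon E\to\mathfrak g_{\mathbb Q}$ is a polynomial vanishing at $0$.

*The orbit closure.* Define rational polynomial maps into $\mathfrak g_{\mathbb Q}^{k+1}\oplus\mathbb Q$ by
$$\Xi_l(y,a,z)=\Bigl(\bigl(\xi_l(y+j\mathbf n(a,z))\bigr)_{j=0}^k,\ \delta_{l1}z\Bigr).$$
Let $\mathfrak h$ be the Lie algebra generated by the values of all the $\Xi_l$, and let $H\le G^{k+1}\times\mathbb R$ be the corresponding connected rational subgroup.

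The span of the values of $\Xi_1$ contains $(0,1)$. Otherwise some rational linear functional would vanish on these values and equal $-1$ at $(0,1)$. This would give linear functionals $\lambda_j$ with
$$\sum_j(\lambda_j\circ\xi_1)(y+j\mathbf n(a,z))=z,$$
contrary to Theorem 3.3. Hence $H$ contains $\{1\}\times\mathbb R$.

*Equidistribution.* Restrict $(y,a,z)$ to a coset of a finite index subgroup on which all the points $\gamma(y+j\mathbf n(a,z))\Gamma$ are constant. On this coset, (4.4) averages the function $\psi_0\otimes\dots\otimes\psi_k\otimes e$ along the sequence
$$\exp\Bigl(\sum_l\alpha_l\Xi_l(y,a,z)\Bigr)\,x_0,$$
where $x_0$ is a rational point of $(G/\Gamma)^{k+1}\times\mathbb T$. The sequence lies in the nilmanifold $Hx_0$.

A nontrivial horizontal character of $Hx_0$ is given by a nonzero rational functional $\eta$ on $\mathfrak h$ that vanishes on $[\mathfrak h,\mathfrak h]$. The values of the $\Xi_l$ generate $\mathfrak h$, so some $\eta\circ\Xi_l$ is nonzero. Thus $\sum_l\alpha_l\,\eta\circ\Xi_l$ is a nonzero polynomial with coefficients in $C$ and no constant term. Its restriction to the coset has an irrational coefficient in top degree.

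By Weyl's theorem and Theorem A.4(1), the sequence is well distributed in $Hx_0$. The Haar measure of $Hx_0$ is invariant under rotation of the last coordinate, so the mean over the coset is zero. This holds for every coset, and (4.4) vanishes. ∎

### 4.3. Finite sets of recurrence

Fix an irrational $\theta$, and let $J\subseteq\mathbb T$ be the open arc $(1/3,2/3)$.

**Corollary 4.5.** *There is a finite set $\Omega\subseteq\{(a,z)\in W\times\mathbb Z:\theta z\in J\}$ with the following property. For every $\Lambda$-system and every $A$ with $\mu(A)\ge1/k$, some $(a,z)\in\Omega$ satisfies*
$$m_A(a,z):=\mu\Bigl(\bigcap_{j=0}^kT_{j\mathbf n(a,z)}^{-1}A\Bigr)>0 .$$

*Proof.* Let $\psi\geq0$ be a continuous function supported in $J$, with integral $1$. Approximate $\psi$ uniformly by trigonometric polynomials and apply Theorem 4.1 to the nonzero multiples of $\theta$. Together with Theorem A.1, this gives
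$$\mathbb E_{a,z}\,\psi(\theta z)\,m_A(a,z)=\mathbb E_{a,z}\,m_A(a,z)>0$$
whenever $\mu(A)>0$. So in every system some $(a,z)$ with $\theta z\in J$ works.

Coding by $A$, it suffices to consider invariant measures on $\{0,1\}^\Lambda$ that give measure at least $1/k$ to the cylinder $A=\{x:x_0=1\}$. These measures form a compact set, and each condition $m_A(a,z)>0$ is open. A finite subcover gives $\Omega$. ∎

## 5. Proof of Theorem 1.1

### 5.1. Reduction to two parameters

The rank of $\Lambda$ grows with $k$. We replace $t$ by a prime to obtain rank two. This is what keeps the number of colours bounded in Section 5.2.

**Proposition 5.1.** *For every $k$ there are a finite set $R_k\subseteq\mathbb Z^2$ and a periodic function $h_k\colon\mathbb Z\to\mathbb T$ with the following properties.*

1. *For every $\mathbb Z^2$-system and every $A$ with $\mu(A)\geq1/k$, some $u\in R_k$ satisfies $\mu\bigl(\bigcap_{j=0}^kT_{ju}^{-1}A\bigr)>0$.*
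2. *For all $(u_1,u_2)\in R_k$ and $m\in\mathbb Z$,*
$$h_k(m+u_1)+h_k(m+u_2)-2h_k(m)\in J.$$

*Proof.* Take $\Omega$ from Corollary 4.5. Since $\Omega$ is finite and $J$ is open, there are a prime $p>N$ and an integer $b$ such that $bz/p\in J$ for all $(a,z)\in\Omega$.

Represent the coordinates of elements of $\Lambda$ by integer polynomials of degree at most $N$ with no constant term. Define a homomorphism $\ell\colon\Lambda\to\mathbb Z^2$ by
$$\ell(s,v)=\bigl(s(p)/p,\ v(p)/p\bigr),$$
and put $R_k=\ell(\mathbf n(\Omega))$. Property (1) follows by applying Corollary 4.5 to the action $(T_{\ell(y)})_{y\in\Lambda}$.

Since $p>N$, the formula $\operatorname{Exp}(x)=\sum_{i\le N}x^i/i!$ defines a homomorphism from $p\mathbb Z$ to the units of $\mathbb Z/p^{N+1}\mathbb Z$. Put $\beta=\operatorname{Exp}(p)$, so that $\beta\equiv1\pmod p$. If $(u_1,u_2)=\ell(\mathbf n(a,z))$, then substituting $t=p$ in (3.1) gives
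$$\beta^{u_1}+\beta^{u_2}\equiv2+zp^N\pmod{p^{N+1}}.$$
Define $h_k(m)=b\beta^m/p^{N+1}\in\mathbb T$. This function is periodic, and the expression in (2) equals $b\beta^mz/p=bz/p\in J$. ∎

Property (2) shows that $0\notin R_k$.

### 5.2. Gluing the finite sets

We place the sets $R_k$ at widely separated scales, as in Kříž's construction [K]; see also [Gr2]. Five translates of the resulting function take care of the carries.

*Proof of Theorem 1.1.* Let $L_k\geq1$ bound the absolute values of the coordinates of the elements of $R_k$. Choose $M_k\geq20L_k$ divisible by $5$ and by the period of $h_k$. Put $Q_1=1$ and $Q_{k+1}=Q_kM_k^2$. Define
$$R'_k=\{Q_k(u_1+M_ku_2):(u_1,u_2)\in R_k\},\qquad R=\bigcup_{k\geq1}\{|n|:n\in R_k'\}.$$
No element of $R_k'$ is zero.

*Recurrence.* Given $(X,\mu,T)$ and $A$ with $\mu(A)>0$, take any $k\geq1/\mu(A)$. Apply Proposition 5.1(1) to the action $T_{(u_1,u_2)}=T^{Q_k(u_1+M_ku_2)}$. We obtain $n\in R_k'$ with $\mu(\bigcap_{j=0}^kT^{-jn}A)>0$. This measure is unchanged when $n$ is replaced by $-n$. Since $k$ can be arbitrarily large, (1) follows.

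*The colouring.* The *digits at level $k$* of an integer $x$ are
$$d_k(x)=\lfloor x/Q_k\rfloor\bmod M_k,\qquad d_k'(x)=\lfloor x/(Q_kM_k)\rfloor\bmod M_k,$$
taken in $[0,M_k)$. Call such a digit *safe* if it lies in $[L_k,M_k-L_k)$. Fix $K$ and put
$$H(x,y)=\sum_{k\le K}h_k\bigl(d_k(x)+d'_k(y)\bigr).$$

Let $k\le K$ and $n=Q_k(u_1+M_ku_2)\in R_k'$. Suppose that the four digits of $x$ and $y$ at level $k$ are safe. Adding $n$ to $x$ or to $y$ then increases its two digits at level $k$ by $u_1$ and $u_2$, and changes no other digit. By Proposition 5.1(2),
$$H(x+n,y)+H(x,y+n)-2H(x,y)\in J.\tag{5.1}$$

Let $\xi=\sum_{k\le K}Q_k(1+M_k)M_k/5$, and let $l\in\{0,\dots,4\}$. Adding $l\xi$ to an integer changes each of its digits at level $k\le K$ by $lM_k/5$ or $lM_k/5+1$, modulo $M_k$. Since $M_k/5-1>2L_k$, each digit is unsafe for at most one value of $l$. There are four digits and five values of $l$. So for all $x,y$ and $n\in R'_k$ with $k\le K$, there is an $l$ such that (5.1) holds at the point $(x+l\xi,y+l\xi)$.

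Divide $\mathbb T$ into six half-open arcs of length $1/6$. Colour $(x,y)$ by the list of the five arcs that contain $H(x+l\xi,y+l\xi)$, for $0\le l\le4$. Suppose that $(x,y)$, $(x+n,y)$ and $(x,y+n)$ have the same colour. Then at each of the five translated points, the left side of (5.1) is at distance less than $1/3$ from $0$. This is impossible for $n\in R'_1\cup\dots\cup R'_K$.

The number of colours is at most $6^5$ for every $K$. By compactness, there is a finite colouring $c$ of $\mathbb Z^2$ with no monochromatic triple $(x,y),(x+n,y),(x,y+n)$ for any $n\in\bigcup_kR_k'$. The colouring
$$\tilde c(x,y)=\bigl(c(x,y),\,c(-x,-y)\bigr)$$
has the same property for all $n\in R$.

Let $X$ be a minimal subsystem of the orbit closure of $\tilde c$ under the two coordinate shifts $S$ and $T$. Let $U\subseteq X$ be a nonempty cylinder that specifies the colour at the origin. Then $U\cap S^{-n}U\cap T^{-n}U=\emptyset$ for all $n\in R$, which is (2). ∎

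*Proof of Corollary 1.2.* (1) ⇒ (2). A translate of $F$ is contained in $\{0,v,\dots,kv\}$ for some $v\in\mathbb Z^d$ and some $k$. Apply Furstenberg's correspondence principle, and then Theorem 1.1(1) to the transformation $T_v$.

(2) ⇒ (3). One of the colour classes has positive upper Banach density.

(3) ⇒ (1). Suppose that $F$ contains $w,w+u,w+v$ with $u,v$ linearly independent. Identify each coset of $\mathbb Zu+\mathbb Zv$ with $\mathbb Z^2$ and colour it by $\tilde c$. Then no set $x+nF$ with $n\in R$ is monochromatic. ∎

### 5.3. Further remarks

**Remark 5.2.** The system in Theorem 1.1(2) cannot have a product extension. Suppose it were a factor of $(Y_1\times Y_2,\sigma\times\mathrm{id},\mathrm{id}\times\tau)$, with $(Y_1,\sigma)$ and $(Y_2,\tau)$ minimal. The preimage of $U$ contains a nonempty open set $U_1\times U_2$. Single recurrence for $\sigma\times\tau$, with a product of invariant measures, gives $n\in R$ such that $U_1\cap\sigma^{-n}U_1$ and $U_2\cap\tau^{-n}U_2$ are both nonempty. Then $U\cap S^{-n}U\cap T^{-n}U\neq\emptyset$, a contradiction. By [DS, Theorem 1.1], the $(S,T)$-regionally proximal relation of our system is therefore nontrivial.

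Theorem 1.1 separates dimension one from dimension two. We do not know whether the same happens in higher dimensions.

**Question 5.3.** Let $d\geq2$. Is there a set of differences that is good for every finite pattern in $\mathbb Z^d$, but not for $d+1$ commuting transformations?

The hypersurface $e^{s_1}+\dots+e^{s_{d+1}}=d+1$ is a natural candidate. However, our proofs of Lemma 3.4 and Proposition 4.4 use the fact that the pattern lies on a line.

## Appendix A. General facts about averages, nilsystems and partitions

**Theorem A.1.** *Let $p_0,\dots,p_k\colon\mathbb Z^b\to\mathbb Z^d$ be polynomials. In every $\mathbb Z^d$-system and for all bounded $f_j$, the averages of $\prod_jT_{p_j(w)}f_j$ converge in $L^2$ along every Følner sequence, to a limit that does not depend on the sequence* [W, Z]. *If $p_j(0)=0$ for all $j$ and $\mu(A)>0$, then $\mathbb E_w\,\mu(\bigcap_jT_{p_j(w)}^{-1}A)>0$* [BL1, BM].

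A weight $e(\theta z)$ is covered by taking the product with a rotation.

**Theorem A.2** ([HK1, HK2, Gr1, TZ]). *Let $H,H'$ be subgroups of $\mathbb Z^d$, and consider a $\mathbb Z^d$-system.*

1. *$\mathcal N_H$ is a factor, it is unchanged when $H$ is replaced by a subgroup of finite index, and $\mathbb E(\cdot|\mathcal N_H)$ maps the $L^2$ space of every factor into itself.*
2. *(Concatenation.) $\mathcal N_H\cap\mathcal N_{H'}=\mathcal N_{H+H'}$.*
3. *If the system is ergodic, then $\mathcal N_{\mathbb Z^d}$ is an inverse limit of ergodic nilsystems. These are uniquely ergodic, and their continuous functions give nilsequences along every orbit.*
4. *Dual functions along $H$ span a dense subspace of $L^2(\mathcal N_H)$. If $D$ is such a function, then for almost every $x$ the sequence $(D(T_ux))_{u\in H}$ is a uniform limit of nilsequences.*

The last assertion follows from (3), applied to the ergodic components of the action of $H$. On an ergodic component, a dual function depends only on the projections of the $f_\omega$ to the Host–Kra factor. Hölder's inequality and the pointwise ergodic theorem give $\|D\|_\infty\le\prod_\omega\|f_\omega\|_{2^s-1}$. Finally, dual functions of continuous functions on a nilsystem are continuous.

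**Theorem A.3** ([DFKS, Theorem 2.5]). *Let $p_1,\dots,p_k\colon\mathbb Z\to\mathbb Z^d$ be nonconstant polynomials with integer coefficients and nonconstant pairwise differences. Let $v_j$ be the leading coefficient of $p_j$. There is $s$ such that, in every $\mathbb Z^d$-system and for all bounded $f_0,\dots,f_k$,*
$$\mathbb E_r\int f_0\prod_{j=1}^kT_{p_j(r)}f_j\,d\mu=0$$
*whenever the box seminorm of $f_0$ along $\mathbb Zv_1,\dots,\mathbb Zv_k$, each repeated $s$ times, is zero.*

This form follows from the cited one by composing the integrand with $T_{-p_1(r)}$.

**Theorem A.4.** *Let $G/\Gamma$ be a nilmanifold with $G$ connected and simply connected.*

1. *A polynomial sequence on $\mathbb Z^b$ is well distributed in $G/\Gamma$ if and only if its projection to the torus $G/[G,G]\Gamma$ is well distributed* [Lei].
2. *Every nilsequence on $\mathbb Z$ can be written as $\phi(g^ry)$, on a possibly different nilmanifold of the same kind* [Lei].
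3. *If $s$ exceeds the step of $G$, then $g^ry$ is a fixed continuous function of $(g^{r+\omega\cdot h}y)_{\omega\in\{0,1\}^s\setminus\{0\}}$, defined on a compact set. The function does not depend on $g$, $y$, $r$ or $h\in\mathbb Z^s$* [GT, Proposition 11.5].

**Theorem A.5** (Graham and Rothschild [GR]). *Let $l\le M$ and $c$ be positive integers, and let $N$ be large. For every $c$-colouring of the partitions of $[N]$ into $l$ blocks, there is a partition of $[N]$ into $M$ blocks all of whose coarsenings with $l$ blocks have the same colour.*

**Theorem A.6** (Sam and Snowden [SS, Section 8.1]). *Consider contravariant functors from the category of finite nonempty sets and surjections to abelian groups. Every subfunctor of a finitely generated functor is finitely generated.*
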